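\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\aone}{\mathbb A^1}
\newcommand{\pone}{\mathbb P^1}
\renewcommand{\O}{\mathcal O}
\renewcommand{\L}{\mathcal L}
\newcommand{\B}{\mathscr B}
\newcommand{\V}{\mathscr V}
\newcommand{\KM}{\mathbf K^{M}}
\newcommand{\KMW}{\mathbf K^{MW}}
\newcommand{\I}{\mathbf I}
\newcommand{\Hyp}{\mathsf H}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\CHW}{\widetilde{CH}{}}
\newcommand{\KSp}{\widetilde{KSp}{}_0}
\newcommand{\et}{\text{\'et}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cd}{\operatorname{cd}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
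\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Rank two vector bundles on smooth affine\\ threefolds over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify rank $2$ vector bundles on smooth affine threefolds over an arbitrary field, in terms of twisted symplectic K-theory and Milnor--Witt K-cohomology. We then find all fields over which a simpler invariant suffices. For a perfect field $k$, Chern classes give a classification on every threefold if and only if all finite extensions of $k$ have odd degree and $\cd_3(k)\leq 1$. The Euler class classifies oriented bundles if and only if $\cd_2(k)\leq 1$ and $\cd_3(k)\leq 1$. Imperfect fields obey analogous criteria. Over a finite field, the failure of Chern classes to classify is bounded by the homology of the dual complex at infinity.
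\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
In this paper a \emph{threefold} over a field $k$ is a connected smooth affine $k$-scheme of dimension $3$. Let $\V_2(X)$ denote the set of rank $2$ vector bundles on a threefold $X$, up to isomorphism. Asok and Fasel \cite[Theorem 1]{AF} proved that the Chern class map
\[
c=(c_1,c_2):\V_2(X)\longrightarrow Pic(X)\times CH^2(X)
\]
is bijective when $k$ is algebraically closed of characteristic other than $2$; surjectivity goes back to Mohan Kumar and Murthy \cite{MKM}. Our purpose is to determine exactly which fields have this property, and to find the classification over all the others.

For a line bundle $\L$, let $\V_2(X,\L)$ be the set of isomorphism classes of rank $2$ bundles $E$ equipped with an isomorphism $\wedge^2E\cong\L$. Then
\begin{equation}\label{eq:orbits}
\V_2(X)=\coprod_{\L\in Pic(X)}\V_2(X,\L)/\O(X)^\times ,
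\end{equation}
and the Euler class is a map $e:\V_2(X,\L)\to\CHW^2(X,\L)=H^2(X,\KMW_2(\L))$. For a prime $\ell$, consider the following condition on $k$:
\[
(N_\ell)\qquad F^\times=N_{K/F}(K^\times)\cdot F^{\times\ell}\quad\text{for all finite extensions } k\subset F\subset K.
\]
If $k$ is perfect, or if $\ell$ is invertible in $k$, this says that $\cd_\ell(k)\leq1$ (Lemma \ref{lem:norm}).

\begin{thmintro}[See Theorem \ref{thm:euler}, Corollary \ref{cor:chern} and Section \ref{sec:examples}]\label{intro:sharp}
Let $k$ be any field.
\begin{itemize}
\item[i)] The map $c$ is bijective for every threefold over $k$ if and only if all finite extensions of $k$ have odd degree and $(N_3)$ holds. Injectivity alone already forces both conditions. Surjectivity for every threefold is equivalent to the first one.
\item[ii)] The map $e$ is bijective for every threefold over $k$ and every $\L$ if and only if $(N_2)$ and $(N_3)$ hold.
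\end{itemize}
\end{thmintro}

\begin{remintro}
Besides algebraically closed fields, the conditions in (i) hold for the quadratic closure of a finite field and for the separable closure of $\mathbb F_3(s)$. They fail for the separable closures of $\mathbb F_2(s)$ and $\mathbb F_3(s,t)$. The conditions in (ii) hold for every $C_1$ field, in particular for finite fields and for function fields of curves over algebraically closed fields.
\end{remintro}

The theorem of Asok and Fasel has been extended in several directions. Over algebraically closed fields, Fasel \cite{Fas} proved cancellation in rank $d-1$ on smooth affine $d$-folds when $d!$ is invertible. Over the same fields, Asok--Fasel--Hopkins \cite{AFH} and Brazelton--Opie--Syed \cite{BOS} studied rank $2$ on fourfolds, and Fasel--Yakerson \cite{FY} treated existence of rank $2$ bundles on normal threefolds. Over $\mathbb R$, there are classification and cancellation results under assumptions on the real locus \cite{BFL,Ler,Sy}. Mohan Kumar's stably free modules \cite{MK} show that some hypothesis on $k$ is needed. We deduce Theorem \ref{intro:sharp} from a classification that needs none. The symplectic K-groups and the homomorphisms $\beta_1,\beta_2$ in its statement are defined in Section \ref{sec:spaces}; the latter are induced by the first two Borel classes.

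\begin{thmintro}[See Theorems \ref{thm:unstable} and \ref{thm:stable}]\label{intro:general}
Let $X$ be a threefold over any field, and let $\L$ be a line bundle on $X$. The map $\V_2(X,\L)\to\KSp(X,\L)$ is surjective, and its fiber through $E$ is a torsor under the cokernel of
\[
\Delta_E=\beta_2+e(E)\cdot\beta_1:KSp_1(X,\L)\longrightarrow H^3(X,\KMW_4).
\]
The stable classes fit in an exact sequence
\[
CH^3(X)/2\longrightarrow\KSp(X,\L)\longrightarrow\CHW^2(X,\L)\longrightarrow0 .
\]
\end{thmintro}

\begin{remintro}
The first assertion is a twisted symplectic form of the enumeration method of James and Thomas \cite{JT}, which Du \cite{Du} brought to $\aone$-homotopy theory. Away from characteristic $2$, the exact sequence follows from computations in \cite[\S4]{AF}. Its first map is the source of invariants of Atiyah--Rees type \cite{AR}. Over an algebraically closed field that map vanishes because $CH^3(X)/2=0$. Under $(N_2)$ the group $CH^3(X)/2$ can be non-zero, and a main point below is that the map vanishes anyway (Proposition \ref{prop:points}).
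\end{remintro}

When the Euler class is a complete invariant, the image and the fibers of $c$ can be computed. Theorem \ref{thm:fibers} does this, except over imperfect fields of characteristic $2$. It has the following consequence.

\begin{thmintro}[See Theorem \ref{thm:finite}]
Let $X$ be a threefold over a finite field, let $\Gamma$ be the dual complex of the boundary of a strict normal crossings compactification, and set $r_i=\dim H_i(\Gamma,\Z/2)$. The second Chern classes of rank $2$ bundles with a given determinant form a subgroup of $CH^2(X)$ of index dividing $2^{r_1}$. Every non-empty fiber of $c$ has cardinality dividing $2^{r_2}$.
\end{thmintro}

For instance, over any finite field, $c$ is bijective for the complement of a smooth ample divisor in a smooth projective threefold. Both bounds are attained by an example with $\Gamma=\mathbb{RP}^2$ (Remark \ref{rem:rp2}).

Section \ref{sec:spaces} introduces the classifying spaces. The two halves of Theorem \ref{intro:general} are proved in Sections \ref{sec:unstable} and \ref{sec:stable}; in characteristic $2$ we rely on recent work in hermitian K-theory \cite{CHN,Sch}. Section \ref{sec:vanishing} contains the vanishing statements, one of which rests on a formula of Esnault, Kahn, Levine and Viehweg \cite{EKLV}. Section \ref{sec:classification} applies them to vector bundles, and Section \ref{sec:examples} constructs the examples that make Theorem \ref{intro:sharp} sharp.

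\section{Classifying spaces of twisted symplectic bundles}\label{sec:spaces}
This section fixes conventions and constructs two characteristic classes for symplectic forms with values in a line bundle. Its goal is the sum formula of Lemma \ref{lem:whitney}. From now on $X$ is a threefold over $k$, $\L$ is a line bundle on $X$, and $k_0$ is the prime field of $k$.

\subsubsection*{Conventions from $\aone$-homotopy theory}
A \emph{space over $X$} is a Nisnevich sheaf of spaces $\mathscr Y$ on smooth $X$-schemes, and $\mathscr Y(X)$ is its space of sections. Connectivity refers to the homotopy sheaves $\bpi_i$. Cohomology is Nisnevich cohomology unless marked otherwise. Since $X$ has dimension $3$, the Postnikov tower gives the following facts.
\begin{itemize}
\item[(P1)] If $\mathscr Y$ is $2$-connected, then $\mathscr Y(X)\neq\emptyset$, and a choice of section identifies $\pi_0\mathscr Y(X)$ with $H^3(X,\bpi_3\mathscr Y)$.
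\item[(P2)] If $\mathscr Y$ is $3$-connected, then $\mathscr Y(X)$ is connected and $\pi_1\mathscr Y(X)=H^3(X,\bpi_4\mathscr Y)$.
\end{itemize}

The scheme $X$ is essentially smooth over $k_0$. Pullback from $k_0$ to $X$ therefore commutes with $\aone$-localization and with the formation of fibers and homotopy sheaves \cite[Appendix A]{Hoy}. Our classifying spaces and coefficient sheaves are, Zariski locally on $X$, pulled back from $k_0$. Hence Morel's results \cite{Mor} apply to them even when $k$ is imperfect. In particular, the cohomology of such a strictly $\aone$-invariant sheaf $\mathbf A$ is computed by the Rost--Schmid complex. Its term of degree $n$ is a sum, over the points $x$ of codimension $n$, of copies of the contractions $\mathbf A_{-n}(k(x))$. Note that $H^3(X,-)$ is right exact.

Let $\I^n$ be the sheaf of $n$-th powers of the fundamental ideal in the Witt ring of symmetric bilinear forms. There are exact sequences
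\begin{equation}\label{eq:MW}
\begin{gathered}
0\to\I^{n+1}(\L)\to\KMW_n(\L)\to\KM_n\to0,\\
0\to\I^{n+1}(\L)\to\I^n(\L)\to\KM_n/2\to0;
\end{gathered}
\end{equation}
see \cite[\S5]{AF}, and \cite{Kato,Car} in characteristic $2$. Twisting by the square of a line bundle has no effect.

A vector bundle $V$ of rank $r$ has a Thom class in $H^r(V,V\setminus0;\KMW_r(\det V))$, characterized by being the standard generator in each trivialization. The Euler class $e(V)$ is its restriction to the zero section. It is multiplicative in direct sums and maps to $c_r(V)$ in $\KM_r$-cohomology. For $r\geq2$, the space $\A^r\setminus0$ is $\aone$-$(r-2)$-connected, and the standard generator induces an isomorphism $\bpi^{\aone}_{r-1}(\A^r\setminus0)\cong\KMW_r$ \cite[Theorem 6.40]{Mor}.

\subsubsection*{The spaces $\B_n$}
An \emph{$\L$-symplectic bundle} is a vector bundle $M$ with a non-degenerate alternating form $\wedge^2M\to\L$. The isometry classes in rank $2$ are the elements of $\V_2(X,\L)$. For a vector bundle $P$, put
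\[
\Hyp(P)=P\oplus\Hom(P,\L),\qquad \langle(p,\phi),(p',\phi')\rangle=\phi'(p)-\phi(p'),
\]
and write $\Hyp=\Hyp(\O_X)$. Since $X$ is affine, an $\L$-symplectic bundle with a Lagrangian subbundle $P$ is isometric to $\Hyp(P)$. Thus $M\perp(-M)\cong\Hyp(M)$, and every $M$ is an orthogonal summand of some $\Hyp^n$. Let $\KSp(X,\L)$ be the rank zero subgroup of the Grothendieck group of $\L$-symplectic bundles. It is the colimit of the sets of isometry classes under $M\mapsto M\perp\Hyp$.

Let $\B_n$ be the $\aone$-localization, over $X$, of the stack of $\L$-symplectic bundles of rank $2n$, pointed by $\Hyp^n$. Let $\B$ be the colimit of the $\B_n$ under $M\mapsto M\perp\Hyp$, and define $KSp_1(X,\L)=\pi_1\B(X)$.

\begin{prop}\label{prop:rep}
The set $\pi_0\B_n(X)$ is the set of isometry classes of $\L$-symplectic bundles of rank $2n$, and so $\pi_0\B(X)=\KSp(X,\L)$. Each $\B_n$ is $1$-connected. The map $\B_{n-1}\to\B_n$ is $\aone$-equivalent to the projection from the complement of the zero section in the universal bundle, and its fiber is locally $\A^{2n}\setminus0$.
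\end{prop}

\begin{proof}
Isometry classes are $\aone$-invariant on smooth affine $X$-schemes. For trivial $\L$ this is \cite[Theorem 3.3.3]{AHW}, and the general case follows by Quillen patching \cite[Theorem 3.2.5]{AHW}. The first statement is then the representability theorem \cite[Theorem 2.3.5]{AHW} for the $X$-group scheme of isometries of $\Hyp^n$. (This argument applies to smooth affine schemes of any dimension.)

The scheme of isometric embeddings $\Hyp\to M$ is an affine space bundle over $M\setminus0$, which gives the description of $\B_{n-1}\to\B_n$. Locally $\B_n$ is $BSp_{2n}$. The remaining statements follow from the $\aone$-connectedness of $Sp_{2n}$ and the fiber sequences recalled in \cite[\S2]{AF}.
\end{proof}

It follows that $\B_n\to\B$ has $2n$-connected fiber, so the cofiber $\B/\B_n$ is $(2n+1)$-connected.

\subsubsection*{Borel classes}
The determinant of an $\L$-symplectic bundle of rank $2n$ is canonically $\L^{\otimes n}$. By Proposition \ref{prop:rep}, the universal Thom class lies in $H^{2n}(\B_n,\B_{n-1};\KMW_{2n}(\L^{\otimes n}))$. By connectivity, it extends uniquely to the pair $(\B,\B_{n-1})$. For $n=1,2$ we obtain maps
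\[
b_1:\B\longrightarrow K(\KMW_2(\L),2),\qquad b_2:\B\longrightarrow K(\KMW_4,4),
\]
where $b_n$ comes with a null-homotopy on $\B_{n-1}$ and restricts to the Euler class on $\B_n$. These are twisted versions of the Borel classes of Panin and Walter \cite{PW}. By construction, $b_1$ is an isomorphism on $\bpi_2$, and $b_2$ identifies $\bpi_3$ of the fiber of $\B_1\to\B$ with $\KMW_4$. On fundamental groups of spaces of sections they induce
\[
\beta_1:KSp_1(X,\L)\to H^1(X,\KMW_2(\L)),\qquad \beta_2:KSp_1(X,\L)\to H^3(X,\KMW_4).
\]

\begin{lem}\label{lem:whitney}
The class $b_1$ is additive in orthogonal sums. In $H^4(\B_1\times\B,\KMW_4)$, the universal objects $E$ and $M$ satisfy
\[
b_2(E\perp M)=b_2(M)+b_1(E)\,b_1(M).
\]
\end{lem}

\begin{proof}
The functors $M\mapsto\Hyp\perp M$ and $M\mapsto M\perp\Hyp$ are isomorphic, and a class of degree at most $4$ on $\B$ is determined by its restriction to $\B_2$. Hence $b_i(\Hyp\perp M)=b_i(M)$. Additivity of $b_1$ therefore holds on $\B_m\vee\B_n$. It then holds on $\B_m\times\B_n$, because $\B_m\wedge\B_n$ is $3$-connected.

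Let $d$ be the difference of the two sides of the displayed formula. It vanishes on the retract $*\times\B$, so it belongs to the direct summand $\widetilde H^4(\B_1\wedge\B_+,\KMW_4)$. It vanishes on $\B_1\times\B_1$, where $b_2(M)=0$ and the formula is the multiplicativity of the Euler class. Thus $d$ comes from $\widetilde H^4(\B_1\wedge(\B/\B_1),\KMW_4)$. This group is zero, since the smash product of a $1$-connected space and a $3$-connected space is $5$-connected.
\end{proof}

\section{The non-stable part of the classification}\label{sec:unstable}
Here we count the rank $2$ bundles in a stable symplectic class, and we find an element of rank $12$ in $GW(k_0)$ that annihilates the resulting group. This is the reason that only the primes $2$ and $3$ occur in Theorem \ref{intro:sharp}.

\begin{thm}\label{thm:unstable}
The map $\V_2(X,\L)\to\KSp(X,\L)$ is surjective. Its fiber through $E$ is a torsor under the cokernel of $\Delta_E=\beta_2+e(E)\cdot\beta_1$.
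\end{thm}

\begin{proof}
Let $\mathscr P$ be the fiber of $b_2$. The null-homotopy of $b_2$ on $\B_1$ gives a map $\B_1\to\mathscr P$ over $\B$. On fibers over $\B$, this is a map from a $2$-connected space to $K(\KMW_4,3)$ that is an isomorphism on $\bpi_3$. So $\B_1\to\mathscr P$ has $3$-connected fibers, and (P2) gives $\V_2(X,\L)=\pi_0\mathscr P(X)$.

Consider the fiber sequence
\[
\mathscr P(X)\longrightarrow\B(X)\longrightarrow K(\KMW_4,4)(X).
\]
Its base is connected, with fundamental group $H^3(X,\KMW_4)$. Hence $\pi_0\mathscr P(X)\to\pi_0\B(X)$ is surjective, and its fibers are the orbits of this group. The stabilizer of $E$ is the image of
\begin{equation}\label{eq:loop}
(b_2)_*:\pi_1(\B(X),E)\longrightarrow H^3(X,\KMW_4).
\end{equation}

The map $E\perp-:\B\to\B$ is an equivalence. Indeed, locally on $X$ its stages $\B_n\to\B_{n+1}$ are homotopic to the stabilization maps. So every loop at $E$ has the form $E\perp u$ with $u\in KSp_1(X,\L)$. Pull back the formula of Lemma \ref{lem:whitney} along $(E,u):S^1\times X\to\B_1\times\B$, where $S^1$ is the simplicial circle. The result says that \eqref{eq:loop} sends $E\perp u$ to $\beta_2(u)+e(E)\beta_1(u)$.
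\end{proof}

For a smooth scheme $Y$, an element of $K_1(Y)$ defines a virtual bundle on $S^1\times Y$. Taking its fourth Chern class gives a homomorphism
\[
c_4:K_1(Y)\longrightarrow H^3(Y,\KM_4).
\]
When $\L$ is trivial, $b_2$ maps to $c_4$ in $\KM_4$-cohomology, as one checks on $\B_2$. In that case $\beta_2$ lifts the composite of $c_4$ with the forgetful map.

\begin{prop}\label{prop:twelve}
There is an element $\delta\in GW(k_0)$ of rank $12$ that annihilates $\coker\Delta_E$ for all $X$, $\L$ and $E$.
\end{prop}

\begin{proof}
We adapt \cite[Proposition 3.2]{AF} to all characteristics. Let $Q_7\simeq\A^4\setminus0$ be the quadric $\sum_{i=1}^4x_iy_i=1$ over $k_0$. By Suslin's theorem \cite{Sus}, $(x_1,x_2,x_3^2,x_4^3)$ is the first column of a matrix $g\in SL_4(Q_7)$. The top Chern class is induced by the Thom class. So, up to sign, $c_4(g)$ is the pullback along this column of the generator of $H^3(\A^4\setminus0,\KM_4)=\Z$, and $c_4(g)=\pm6$.

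Dualizing does not change $c_4$. Hence the symplectic matrix $g\oplus(g^t)^{-1}$ has $c_4=\pm12$, and its image under $\beta_2$ in $H^3(Q_7,\KMW_4)=GW(k_0)$ is $\pm\delta$ with $\delta$ of rank $12$. The composite
\[
Q_7\longrightarrow\Omega BSp\xrightarrow{\ \Omega b_2\ }K(\KMW_4,3)
\]
then induces multiplication by $\pm\delta$ on $\bpi_3^{\aone}=\KMW_4$.

Since $\L$ and $E$ are locally trivial, the cokernel $\mathbf T$ of $\bpi_4(\B,E)\to\KMW_4$ is annihilated by $\delta$. Apply (P2) to the $3$-connected cover of $(\B,E)$. We find that the image of \eqref{eq:loop} contains the image of $H^3(X,\bpi_4(\B,E))$. By right exactness of $H^3$, the group $\coker\Delta_E$ is a quotient of $H^3(X,\mathbf T)$.
\end{proof}

\section{Symplectic K-theory and the Euler class}\label{sec:stable}
In this section we show that the stable classes with trivial Euler class come from closed points. We then give an elementary construction of relations among hyperbolic classes, for use in Section \ref{sec:vanishing}.

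\subsubsection*{The kernel of the first Borel class}
\begin{lem}\label{lem:contraction}
Over $k_0$, the hyperbolic map $\bpi_3^{\aone}(BGL)\to\bpi_3^{\aone}(BSp)$ becomes surjective after $3$-fold contraction. In characteristic $2$, we have $\bpi_3^{\aone}(BSp)_{-3}=0$.
\end{lem}

\begin{proof}
In characteristic other than $2$, the contracted map is the surjection $\Z\to\mathbf{GW}^3_0=\Z/2$; see \cite[Proposition 4.4, Remark 4.5 and the proof of Lemma 4.11]{AF}.

Let $F$ be a field of characteristic $2$. The split affine quadric $Q_6$ over $F$ is $\aone$-equivalent to $(\pone)^{\wedge3}$ \cite{ADF}. By \cite[Theorem 6.13]{Mor} and representability,
\[
\bpi_3^{\aone}(BSp)_{-3}(F)=\KSp(Q_6,\O).
\]
As in \cite{Sch}, let $GW^{[r]}$ and $KO^{[r]}$ be the hermitian K-theories of $r$-shifted genuine symmetric and symmetric forms. We use the following facts.
\begin{itemize}
\item On rings, $GW_0^{[2]}$ is the Grothendieck group of symplectic modules \cite[\S1]{Sch}.
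\item On smooth schemes over a field, $GW^{[r]}_n\to KO^{[r]}_n$ is bijective for $n\geq r-1$ and injective for $n=r-2$ \cite[Theorem 1.2]{Sch}.
\item On such schemes $KO^{[r]}$ is $\aone$-invariant, satisfies Nisnevich descent, and has $\pone$-loop space $KO^{[r-1]}$ (\cite{CHN}; see also \cite[\S1 and Proposition 3.2]{Sch}).
\item $GW_0^{[1]}(F)=0$ \cite[Lemma 2.1]{Sch}.
\end{itemize}
The first three embed $\KSp(Q_6,\O)$ in the reduced part of $KO_0^{[2]}(Q_6)$, which is $KO_0^{[-1]}(F)$. In $KO$, a double shift exchanges symmetric and skew-symmetric forms, and these coincide in characteristic $2$. Hence $KO_0^{[-1]}(F)\cong KO_0^{[1]}(F)\cong GW_0^{[1]}(F)=0$.
\end{proof}

The functor $\Hyp$ defines a homomorphism $\widetilde K_0(X)\to\KSp(X,\L)$, which is invariant under the duality $\Hom(-,\L)$. For a closed point $x$, this duality sends $[\O_x]$ to $-[\O_x]$, so $2\Hyp[\O_x]=0$. Thus $[x]\mapsto\Hyp[\O_x]$ defines a homomorphism
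\[
\alpha:CH^3(X)/2\longrightarrow\KSp(X,\L).
\]

\begin{thm}\label{thm:stable}
The sequence of abelian groups
\[
CH^3(X)/2\xrightarrow{\ \alpha\ }\KSp(X,\L)\xrightarrow{\ b_1\ }\CHW^2(X,\L)\longrightarrow0
\]
is exact. In characteristic $2$, the map $\alpha$ is zero.
\end{thm}

\begin{proof}
The map $b_1$ is a homomorphism by Lemma \ref{lem:whitney}. The fibers of $\B\to K(\KMW_2(\L),2)$ are $2$-connected. By (P1), $b_1$ is surjective and its kernel is the image of $H^3(X,\bpi_3\B)$. The composite $b_1\alpha$ is zero, because $[\O_x]$ vanishes on $X\setminus x$ and restriction to $X\setminus x$ is injective on $\CHW^2$.

By Lemma \ref{lem:contraction} and the Rost--Schmid complex, $H^3(X,\bpi_3\B)$ is zero in characteristic $2$, and in general it is a quotient of $H^3(X,\bpi_3^{\aone}BGL)=CH^3(X)$. Compare the $2$-connected covers of $BGL$ and $\B$. We see that every element of $\ker b_1$ has the form $\Hyp(\xi)$, where $\xi\in\widetilde K_0(X)$ is the image of a class in $H^3(X,\bpi_3^{\aone}BGL)$. That class vanishes outside finitely many closed points, and hence so does $\xi$. By localization in K-theory, $\xi$ is a linear combination of classes $[\O_x]$.
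\end{proof}

Together with Theorem \ref{thm:unstable}, this shows that $e:\V_2(X,\L)\to\CHW^2(X,\L)$ is surjective over every field.

\subsubsection*{Relations from symmetric forms on a divisor}
\begin{lem}\label{lem:lagrangian}
Let $i:S\hookrightarrow X$ be an effective divisor with $\O(-S)\cong\L$. If $Q$ is a vector bundle on $S$, possibly of non-constant rank, that carries a non-degenerate symmetric form $Q\otimes Q\to\O_S$, then $\Hyp[i_*Q]=0$.
\end{lem}

\begin{proof}
Identify $\L$ with the ideal of $S$. Choose a surjection from a free module $P$ onto $Q$, and lift the form to a symmetric form $b$ on $P$. The kernel $P'$ of $P\to Q$ is projective, of the same rank as $P$, and $b(P',P)\subset\L$. Define
\[
j:P'\longrightarrow\Hyp(P),\qquad j(p)=(p,b(p,-)).
\]
Its image is isotropic because $b$ is symmetric.

We claim that $j$ is locally split injective. This is clear outside $S$. At a point of $S$, write $\L=(s)$ and $P=P_1\oplus P_2$, where $P_1/sP_1\cong Q$ and $P_2$ maps to zero. Then $P'=sP_1\oplus P_2$, and $b$ is non-degenerate on $P_1$. The composite of $j$ with the projection to $\Hom(P_1,\L)\oplus P_2$ is triangular with invertible diagonal entries, which proves the claim.

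Thus $P'$ is a Lagrangian subbundle of $\Hyp(P)$, and $\Hyp(P)\cong\Hyp(P')$. Since $[i_*Q]=[P]-[P']$, the lemma follows.
\end{proof}

\section{Vanishing theorems}\label{sec:vanishing}
We now bring in the conditions $(N_\ell)$. After recording their basic properties, we show that they kill the groups and maps found in the last two sections.

\subsubsection*{Norm conditions and divisibility}
\begin{lem}\label{lem:norm}
Let $\ell$ be a prime.
\begin{itemize}
\item[i)] If $(N_\ell)$ fails, it fails for a pair $F\subset K$ with $F/k$ separable and $K/F$ simple.
\item[ii)] If $\ell$ is invertible in $k$, or if $k$ is perfect, then $(N_\ell)$ is equivalent to $\cd_\ell(k)\leq1$.
\item[iii)] If all finite extensions of $k$ have odd degree, then $(N_2)$ holds.
\end{itemize}
\end{lem}

\begin{proof}
For (i), assume that the condition holds for all such pairs. We may assume that $k$ has characteristic $p>0$. For $F/k$ finite, let $F_s$ be the separable closure of $k$ in $F$, and write $[F:F_s]=p^r$. We claim that $N_{F/F_s}:x\mapsto x^{p^r}$ is bijective modulo $\ell$-th powers. This is clear if $\ell\neq p$ or $r=0$. Otherwise choose $a\in k\setminus k^p$. The condition for $k\subset k(a^{1/p})$ gives $k=k^p(a)$. Then $[F_s:F_s^p]=p$, so $F=F_s^{1/p^r}$ and the norm is bijective. The claim, together with $N_{F/F_s}N_{K/F}=N_{K_s/F_s}N_{K/K_s}$, reduces an arbitrary pair to the separable pair $F_s\subset K_s$.

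For (ii), both conditions hold if $k$ is perfect of characteristic $\ell$. Suppose $\ell$ is invertible. By the previous paragraph only separable pairs matter. If $\cd_\ell(k)\leq1$, corestriction is surjective on $H^1(-,\mu_\ell)$, which is $(N_\ell)$. Conversely, $(N_\ell)$ makes norms surjective for cyclic extensions of degree $\ell$, and this implies $\cd_\ell(k)\leq1$ \cite[Theorem 6.1.8]{GS}.

In (iii), every element of $F$ is a square.
\end{proof}

\begin{prop}\label{prop:divisible}
If $(N_\ell)$ holds, then $H^3(X,\KM_4)$ is $\ell$-divisible. If $(N_2)$ holds, then $H^3(X,\KMW_4)\to H^3(X,\KM_4)$ is an isomorphism.
\end{prop}

\begin{proof}
The group $H^3(X,\KM_4)$ is generated by pairs $(a,x)$, where $x$ is a closed point and $a\in k(x)^\times$. Put $F=k(x)$, and let $x'$ be the tautological rational point of $X_F$. The group $CH^3(X_{\bar k})$ is divisible, since it is generated by images of Picard groups of smooth affine curves. So there is a finite extension $K/F$ with $[x'_K]=\ell z$ in $CH^3(X_K)$. Modulo $\ell$-th powers we may assume that $a=N_{K/F}(b)$. If $f:X_K\to X$ is the projection, then $(a,x)=f_*(b\cdot[x'_K])=\ell f_*(b\cdot z)$.

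Now assume $(N_2)$, and let $a,b\in F^\times$. Either $a$ is a square or $b$ is a norm from $F(\sqrt a)$. In both cases the Pfister form $\langle1,-a\rangle\otimes\langle1,-b\rangle$ is isotropic, and hence is zero in the Witt ring. Thus $(\I^5)_{-3}(F)=I^2(F)=0$ and $H^3(X,\I^5)=0$. We conclude by \eqref{eq:MW}.
\end{proof}

\subsubsection*{Cohomology of $\I^3$}
The coniveau spectral sequence for higher Chow groups gives
\begin{equation}\label{eq:chow}
H^{3-q}(X,\KM_3/2)=CH^3(X,q;\Z/2)\qquad(q=0,1).
\end{equation}
Suppose for a moment that $k$ is perfect of characteristic $2$. In the \'etale topology, $\Z/2(3)=\Omega^3_{\log}[-3]$ \cite{GL}, and $\Omega^3_{\log}$ is the kernel of the surjection $1-C:\Omega^3_X\to\Omega^3_X$, with $C$ the Cartier operator. Since $X$ is affine, it follows that
\begin{equation}\label{eq:etale}
H^j_{\et}(X,\Z/2(3))=0\qquad(j\geq5).
\end{equation}

\begin{prop}\label{prop:I3}
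Let $i\in\{2,3\}$.
\begin{itemize}
\item[i)] Assume $(N_2)$, and assume that $k$ is perfect if it has characteristic $2$. Then $H^i(X,\I^3(\L))\to H^i(X,\KM_3/2)$ is an isomorphism.
\item[ii)] If all finite extensions of $k$ have odd degree, then both groups vanish.
\end{itemize}
\end{prop}

\begin{proof}
In characteristic other than $2$, we have $H^i(X,\I^j(\L))=0$ for $j\geq3+\cd_2(k)$ by \cite[Proposition 5.2]{AF}. Both statements then follow from \eqref{eq:MW}.

In characteristic $2$, either hypothesis makes $k$ perfect. A function field $F$ of transcendence degree $3$ over $k$ then has $[F:F^2]=8$, so all its $4$-fold Pfister forms are isotropic. Thus $\I^4(\L)$ vanishes on $X$, which proves (i). In (ii), a transfer argument shows that $H^i(X,\KM_3/2)$ injects into $H^i(X_{\bar k},\KM_3/2)$. Over an algebraically closed field, higher Chow groups of zero-cycles satisfy \'etale descent \cite[Theorem 3.1]{Gei}. So the latter group vanishes by \eqref{eq:chow} and \eqref{eq:etale}.
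\end{proof}

\subsubsection*{The hyperbolic class of a point}
Let $S$ be a smooth connected variety in characteristic other than $2$, and let $\mathcal H^3$ be the Zariski sheaf associated with $H^3_{\et}(-,\Z/2)$. The Bloch--Ogus spectral sequence gives an exact sequence
\begin{equation}\label{eq:BO}
H^0(S,\mathcal H^3)\xrightarrow{\ d_2\ }CH^2(S)/2\longrightarrow H^4_{\et}(S,\Z/2).
\end{equation}
Let $Q$ be a quadratic bundle on $S$ whose generic fiber lies in $I^3(k(S))$. It has an Arason invariant $e^3(Q)\in H^0(S,\mathcal H^3)$ and a Clifford invariant $w(Q)\in Pic(S)/2$. Esnault, Kahn, Levine and Viehweg \cite[Theorem 1]{EKLV} proved that
\begin{equation}\label{eq:EKLV}
d_2(e^3(Q))=c_2(Q)+w(Q)^2\quad\text{in }CH^2(S)/2.
\end{equation}

\begin{prop}\label{prop:points}
If $(N_2)$ holds, then $\alpha:CH^3(X)/2\to\KSp(X,\L)$ is zero.
\end{prop}

\begin{proof}
By Theorem \ref{thm:stable} we may assume that the characteristic is not $2$, so that $\cd_2(k)\leq1$. Fix a closed point $x$.

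For a finite extension $k'/k$, with projection $f:X_{k'}\to X$, a non-zero linear form $k'\to k$ defines a transfer on $\L$-symplectic bundles. It sends $\Hyp(P)$ to $\Hyp(f_*P)$. Since $2\Hyp[\O_x]=0$, we may replace $k$ by any extension of $k(x)$ of odd degree, and assume that $x$ is rational.

Because $X$ is affine, there is a finite-dimensional space of sections of $\L^{-1}$, vanishing at $x$, that generates the cotangent space at $x$ and the $1$-jets at all other geometric points. By Bertini's dimension count, a general member has smooth zero scheme. Such a member is defined over $k$, after an extension of odd degree if $k$ is finite. Let $S$ be the component of its zero scheme that contains $x$. Lemma \ref{lem:lagrangian} applies to quadratic bundles on $S$, extended by zero to the other components.

The surface $S$ is affine, so $H^4_{\et}(S,\Z/2)=0$. By \eqref{eq:BO}, there is a class $\xi\in H^0(S,\mathcal H^3)$ with $d_2\xi=[x]$. By the Milnor conjectures in degrees at most $3$, $\xi$ is the Arason invariant of a form $\varphi\in I^3(k(S))$. The residue of $\varphi$ at a point $y$ of codimension $1$ lies in $I^2(k(y))$. Its invariant in $H^2(k(y),\Z/2)$ is the residue of $\xi$, which is zero. Moreover $I^3(k(y))=0$, since $\cd_2(k(y))\leq2$. So $\varphi$ is unramified. By purity on regular surfaces \cite[\S2]{CTS}, it is the Witt class of the generic fiber of a quadratic bundle $Q$ on $S$.

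The signed discriminant of $Q$ is generically trivial, hence trivial, so $\det Q\cong\O_S$. Choose a line bundle $N$ representing $w(Q)$, and let $Q'$ be the orthogonal sum of $Q$ and the hyperbolic plane $N\oplus N^{-1}$. Then $\det Q'$ is trivial, and \eqref{eq:EKLV} gives $c_2(Q')\equiv[x]\bmod 2$. On a smooth surface, an element of $K_0$ with trivial rank and determinant is the class of the zero-cycle $-c_2$. Therefore, with $r$ the rank of $Q'$,
\[
[Q']-r[\O_S]=[\O_x]+2\sum_y n_y[\O_y]\quad\text{in }K_0(S),
\]
where the sum is over closed points. Both $Q'$ and $\O_S$ carry non-degenerate symmetric forms. Pushing forward to $X$ and applying Lemma \ref{lem:lagrangian}, we get $\Hyp[\O_x]=0$.
\end{proof}

\section{Classification by Euler classes and by Chern classes}\label{sec:classification}
This section proves the positive assertions of Theorem \ref{intro:sharp}, computes the fibers of the Chern class map, and treats finite fields.

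\subsubsection*{The Euler class}
\begin{thm}\label{thm:euler}
If $k$ satisfies $(N_2)$ and $(N_3)$, then $e:\V_2(X,\L)\to\CHW^2(X,\L)$ is a bijection.
\end{thm}

\begin{proof}
By Proposition \ref{prop:divisible}, the group $H^3(X,\KMW_4)=H^3(X,\KM_4)$ is $12$-divisible, and $GW(k_0)$ acts on it through the rank. Its quotient $\coker\Delta_E$ is annihilated by $12$, by Proposition \ref{prop:twelve}, and is therefore zero. So $\V_2(X,\L)\to\KSp(X,\L)$ is bijective by Theorem \ref{thm:unstable}. The map $b_1$ is bijective by Theorem \ref{thm:stable} and Proposition \ref{prop:points}.
\end{proof}

\subsubsection*{The Chern classes}
Compose the connecting map of the first sequence in \eqref{eq:MW} with $\I^3(\L)\to\KM_3/2$. This defines
\[
\partial_\L:H^i(X,\KM_2)\longrightarrow H^{i+1}(X,\KM_3/2).
\]

\begin{thm}\label{thm:fibers}
Assume $(N_2)$ and $(N_3)$, and assume that $k$ is perfect if it has characteristic $2$. A pair $(\L,z)\in Pic(X)\times CH^2(X)$ lies in the image of $c$ if and only if $\partial_\L(z)=0$ in $CH^3(X)/2$. In that case $c^{-1}(\L,z)$ is a torsor under
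\[
H^2(X,\KM_3/2)\big/\big(\partial_\L H^1(X,\KM_2)+\O(X)^\times\cdot z\big).
\]
\end{thm}

\begin{proof}
By \eqref{eq:MW} and Proposition \ref{prop:I3}(i), the sequence
\[
\begin{split}
H^1(X,\KM_2)\xrightarrow{\partial_\L}H^2(X,\KM_3/2)&\longrightarrow\CHW^2(X,\L)\\
&\longrightarrow CH^2(X)\xrightarrow{\partial_\L}CH^3(X)/2
\end{split}
\]
is exact. With Theorem \ref{thm:euler}, this gives the first statement. It also shows that the elements of $\V_2(X,\L)$ with $c_2=z$ form a torsor under the cokernel of the first arrow.

By \eqref{eq:orbits}, it remains to divide by units. Rescaling the orientation by $u\in\O(X)^\times$ multiplies the Euler class by $\langle u\rangle=1+\eta[u]$. Multiplication by $\eta[u]$ maps $\KMW_2(\L)$ into $\I^3(\L)$, and the resulting map to $\KM_3/2$ sends $[a][b]$ to $\{u,a,b\}$. So $u$ acts on the torsor as translation by $u\cdot z$.
\end{proof}

For fourfolds over algebraically closed fields, the analogous obstruction appears in \cite{AFH}, and the group $H^2(X,\KM_3/2)$ is used to bound the fibers of $c$ in \cite{BOS}.

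\begin{cor}\label{cor:chern}
If all finite extensions of $k$ have odd degree, then $c$ is surjective. If $(N_3)$ holds as well, then $c$ is bijective.
\end{cor}

\begin{proof}
By Proposition \ref{prop:I3}(ii), $H^3(X,\I^3(\L))=0$, so $\CHW^2(X,\L)\to CH^2(X)$ is onto. The Euler class is always onto, which proves the first statement. Moreover $k$ satisfies $(N_2)$, and it is perfect if it has characteristic $2$. The second statement thus follows from Theorem \ref{thm:fibers} and Proposition \ref{prop:I3}(ii).
\end{proof}

\subsubsection*{Finite fields}
Let $k$ be finite. By resolution of singularities in dimension $3$ \cite{CP}, we can write $X=\overline X\setminus D$, with $\overline X$ smooth, connected and projective, and $D$ a strict normal crossings divisor. Let $D^{[a]}$ be the disjoint union of the $a$-fold intersections of components of $D$. The dual complex $\Gamma$ has one $(a-1)$-simplex for each connected component of $D^{[a]}$. All components here are taken over $k$.

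\begin{thm}\label{thm:finite}
Put $r_i=\dim H_i(\Gamma,\Z/2)$. For each $\L$, the classes $c_2(E)$ with $E\in\V_2(X,\L)$ form a subgroup of $CH^2(X)$ of index dividing $2^{r_1}$. Each non-empty fiber of $c$ has cardinality dividing $2^{r_2}$. In particular, $c$ is bijective if $r_1=r_2=0$.
\end{thm}

\begin{proof}
For a $k$-scheme $Y$ of finite type, let $KC(Y)$ be its Kato complex, with homology $KH_a(Y)$. The term of degree $a$ is the sum of the groups $H^{a+1}(k(y),\Z/2(a))$ over the points $y$ of dimension $a$. We use two results, due to Jannsen and Saito \cite{JS} in all characteristics; see also \cite[Introduction]{KS}. First, if $Y$ is smooth, connected and projective of dimension at most $3$, then $KH_a(Y)=0$ for $a>0$, and pushforward to $\operatorname{Spec}k$ identifies $KH_0(Y)$ with $\Z/2$. Second, there are exact sequences
\[
KH_{q+2}(X)\longrightarrow CH^3(X,q;\Z/2)\longrightarrow H^{6-q}_{\et}(X,\Z/2(3)).
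\]

The sequence of complexes
\[
0\to KC(D^{[3]})\to KC(D^{[2]})\to KC(D^{[1]})\to KC(\overline X)\to KC(X)\to0
\]
is exact, because each point of $D$ contributes the augmented chain complex of a simplex. The first result therefore gives $KH_a(X)\cong\widetilde H_{a-1}(\Gamma,\Z/2)$.

For $q=0,1$ the \'etale cohomology group above vanishes. In characteristic $2$ this is \eqref{eq:etale}; otherwise it holds because the affine scheme $X$ has $2$-cohomological dimension at most $4$. By \eqref{eq:chow}, $CH^3(X)/2$ is a quotient of $H_1(\Gamma,\Z/2)$, and $H^2(X,\KM_3/2)$ is a quotient of $H_2(\Gamma,\Z/2)$. Now apply Theorem \ref{thm:fibers}.
\end{proof}

\section{Products of three punctured lines}\label{sec:examples}
It remains to show that the hypotheses of Theorem \ref{intro:sharp} are necessary. One family of threefolds suffices. The idea of removing a divisor all of whose points have degree divisible by a given prime is Mohan Kumar's \cite{MK}.

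Let $F$ be a field, let $q\in F[t]$ be monic and irreducible of degree $n\geq2$, and put
\[
K=F[t]/(q),\qquad C=\pone_F\setminus\{q=0\},\qquad X=C\times_FC\times_FC.
\]
Let $h_i\in CH^1(X)$ be the class of the divisor on which the $i$-th coordinate is $\infty$.

\begin{lem}\label{lem:product}
For this threefold, the following statements hold.
\begin{itemize}
\item[i)] Degree and norm induce surjections $CH^3(X)\to\Z/n$ and $H^3(X,\KM_4)\to F^\times/N_{K/F}(K^\times)$.
\item[ii)] The group $H^1(X,\KM_2)$ is generated by pullbacks from the three factors.
\item[iii)] The image of $c_4:K_1(X)\to H^3(X,\KM_4)$ lies in $6H^3(X,\KM_4)$.
\end{itemize}
\end{lem}

\begin{proof}
Degree and norm are defined on the proper variety $(\pone)^3$, the latter by Weil reciprocity. The residue field of each point outside $X$ contains a copy of $K$, and $X$ has a rational point. This proves (i).

Let $Y=C^m$ with $m\geq0$. The complement of $Y\times C$ in $Y\times\pone$ is $Y_K$, which is an open subscheme of $\A^m_K$. Hence $Pic(Y_K)=0$ and $K_0(Y_K)=\Z$. Also $\O(Y)^\times=F^\times$, because the boundary divisors of $Y$ in $(\pone)^m$ have linearly independent classes.

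By localization and $Pic(Y_K)=0$, the group $H^1(Y\times C,\KM_2)$ is a quotient of
\[
H^1(Y\times\pone,\KM_2)=H^1(Y,\KM_2)\oplus F^\times\cdot h_{m+1}.
\]
Statement (ii) follows by induction on $m$.

Next, $K_0(Y_K)\to K_0(Y\times\pone)$ is injective, as one sees by pushing forward to $Y$ and taking ranks. So $K_1(Y\times\pone)\to K_1(Y\times C)$ is surjective. By the projective bundle formula and induction, $K_1(X)$ is generated by the classes $a\cdot[N]$, with $a\in F^\times$ and $N=\O(n_1,n_2,n_3)$.

On $S^1\times X$, such a class is the virtual bundle $[N\otimes\Lambda]-[N]$, where $\Lambda$ is the line bundle with monodromy $a$. We have $c_1(\Lambda)=\sigma\{a\}$, where $\sigma$ generates $H^1(S^1,\Z)$. The total Chern class of the virtual bundle is therefore $1+\sigma\{a\}(1+c_1(N))^{-1}$. Since $h_i^2=0$,
\[
c_4(a\cdot[N])=\pm\{a\}\,c_1(N)^3=\pm6\,n_1n_2n_3\,\{a\}\,h_1h_2h_3.\qedhere
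\]
\end{proof}

\begin{prop}\label{prop:normexample}
If $F^\times\neq N_{K/F}(K^\times)F^{\times6}$, then there is a non-free bundle $E\in\V_2(X,\O)$ whose class in $\KSp(X,\O)$ is zero. In particular, its Euler class and Chern classes vanish.
\end{prop}

\begin{proof}
We have $\Delta_\Hyp=\beta_2$, and $\beta_2$ lifts $c_4$. The map $H^3(X,\KMW_4)\to H^3(X,\KM_4)$ is surjective. By Lemma \ref{lem:product}(i) and (iii), $\coker\Delta_\Hyp$ maps onto the non-trivial group $F^\times/N_{K/F}(K^\times)F^{\times6}$. Theorem \ref{thm:unstable} gives an element $E\neq\Hyp$ with the same stable class as $\Hyp$. All orientations of a free bundle are isomorphic, so $E$ is not free.
\end{proof}

\begin{prop}\label{prop:evenexample}
If $n$ is even, then $c$ is neither injective nor surjective.
\end{prop}

\begin{proof}
Let $Z=C\times\{\infty\}\times\{\infty\}$ and $x=(\infty,\infty,\infty)$. The curve $Z$ has trivial normal bundle.

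Take $\L=\O(1,0,0)$. Its restriction to $Z$ has a section $s$ with divisor $x$. In the Rost--Schmid complex of $\KMW_2(\L)$, the element $\langle1\rangle\otimes s$ at the generic point of $Z$ lifts the cycle $[Z]$. Its residue has odd rank at $x$ and is zero elsewhere. So $\partial_\L[Z]=[x]$, which is non-zero in $CH^3(X)/2$ by Lemma \ref{lem:product}(i). Thus $[Z]$ does not lift to $\CHW^2(X,\L)$, and $(\L,[Z])$ is not in the image of $c$.

The function $q$ has divisor $-nx$ on $Z$. As $n$ is even, the form $\langle q\rangle-1\in I(F(Z))$ is unramified on $Z$, and it defines a class $\theta\in H^2(X,\I^3)$. To see that $\theta\neq0$, consider the Bockstein map $H^2(X,\KM_3/2)\to CH^3(X)$. It sends a family of functions on curves, with total divisor $2z$, to the class of $z$. It sends the image of $\theta$ to $-\frac n2[x]$, which is non-zero by Lemma \ref{lem:product}(i).

The connecting map $H^1(X,\KM_2)\to H^2(X,\I^3)$ is zero, by Lemma \ref{lem:product}(ii) and the vanishing of $H^2(C,\I^3)$. So $\theta$ gives a non-zero element of $\CHW^2(X,\O)$ with zero image in $CH^2(X)$. This element is the Euler class of some $E\in\V_2(X,\O)$. The bundle $E$ is not free, and its Chern classes vanish.
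\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:sharp}]
The conditions are sufficient by Theorem \ref{thm:euler} and Corollary \ref{cor:chern}.

Suppose that $k$ has a finite extension of even degree. Then it has a simple one: either the separable part has even degree, or $k$ is imperfect of characteristic $2$. Proposition \ref{prop:evenexample}, with $F=k$, gives a threefold for which $c$ is neither injective nor surjective.

Suppose that $(N_2)$ or $(N_3)$ fails. By Lemma \ref{lem:norm}(i), there is a pair $F\subset K$ as in Proposition \ref{prop:normexample} with $F/k$ finite and separable. Then $X$ is a threefold over $k$ for which neither $e$ nor $c$ is injective.
\end{proof}

The last example is geometrically connected over $F$, but not over $k$ when $F\neq k$. Our definition of a threefold allows this.

\begin{rem}\label{rem:rp2}
Take $F$ finite and $n=2$. Over $K$, the dual complex of $(\pone)^3\setminus X$ is the boundary of an octahedron, on which Frobenius acts antipodally. So $\Gamma=\mathbb{RP}^2$ and $r_1=r_2=1$. By Theorem \ref{thm:finite} and Proposition \ref{prop:evenexample}, $X$ carries exactly two rank $2$ bundles with trivial Chern classes. For determinant $\O(1,0,0)$, the second Chern classes form a subgroup of index exactly $2$.
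\end{rem}

\end{document}
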